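# On induced forests and other sparse induced subgraphs of graphs with no even hole

Claude

*Autonomous unpublished manuscript*

**Abstract.** A hole is an induced cycle with four or more vertices, and a graph is even-hole-free if all its holes have odd length. In 2002, Conforti, Cornuéjols, Kapoor and Vušković showed how to recognize these graphs in polynomial time. Optimizing over them has proved harder. In 2024, Chudnovsky, Gartland, Hajebi, Lokshtanov and Spirkl gave a quasi-polynomial algorithm for Weighted Feedback Vertex Set in even-hole-free graphs. More generally, their algorithm finds a heaviest induced subgraph of bounded treewidth satisfying a fixed CMSO₂ sentence. They asked for polynomial-time algorithms. We give a polynomial-time algorithm for the general problem, and hence for Weighted Feedback Vertex Set.

## 1 Introduction

### 1.1 Definitions

Graphs are finite and simple, and $|G|$ is the number of vertices of $G$. We identify an induced subgraph with its vertex set. All paths are induced, and $P^*$ is the set of vertices of a path $P$ other than its ends. For $X\subseteq V(G)$, $N(X)$ is the set of vertices outside $X$ with a neighbor in $X$, and $N[X]=X\cup N(X)$. The largest size of a stable subset of $X$ is $\alpha(X)$. Two sets *touch* if they share a vertex or an edge joins them. Otherwise they are *anticomplete*.

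A set $X$ *separates* $a$ from $b$ if $a,b$ lie in different components of $G\setminus X$. A *clique cutset* is a clique, possibly empty, that separates some two vertices. A set $S$ is a *minimal separator* if at least two components $A$ of $G\setminus S$ satisfy $N(A)=S$. Every set separating $a$ from $b$ includes a minimal separator that does so.

Tree decompositions and treewidth have their usual meaning. CMSO₂ is monadic second-order logic with quantification over vertex and edge sets and with modular counting [10].

### 1.2 Overview

Deleting a minimum-weight feedback vertex set leaves a maximum-weight induced forest. Whether such a forest can be found in polynomial time in an even-hole-free graph is asked in [6]. The same paper asks this for induced paths, induced matchings and induced subgraphs of bounded treewidth. We answer all of these questions affirmatively.

Our approach is related to that of Cook's thesis [8], which contains joint work with Seymour. Their algorithm for long even holes uses *cleaning*: it lists polynomially many vertex sets, one of which contains the troublesome vertices and avoids the unknown hole. We build such a list for an unknown sparse induced subgraph. Our arguments also resemble two themes from their study of graphs whose holes all have the same length. The first is the analysis of two "spiders" joined at their toes. The second is the use of half-graphs and nested neighborhoods to control holes.

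### 1.3 Related work

**Structural results.** Even-hole-free graphs were first decomposed and recognized in [7]. They have unbounded treewidth even when they contain no $K_4$ [20]. Chudnovsky, Gartland, Hajebi, Lokshtanov and Spirkl proved that their treewidth is $O(\log|G|)$ when the clique number is bounded [5]. They also proved that every even-hole-free graph has a tree decomposition whose bags have stability number $O(\log^{10}|G|)$ [6].

The proof in [6] obtains clique separators from pyramids, and it is the closest precedent for Section 5. The vertex order of Section 4 is related to the central bag method [3], and our threads resemble the heavy vertices of [1].

**Algorithmic results.** The table summarizes results on maximum-weight induced forests.

| Even-hole-free graphs with | Running time | Source |
|---|---|---|
| bounded clique number | polynomial | from [5] |
| no pyramid | polynomial | [1] with [13] |
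| no further restriction | quasi-polynomial | [6]; see also [17] |
| no further restriction | polynomial | Theorem 2.1 |

The pyramid-free case rests on a polynomial bound on the number of minimal separators, which fails once pyramids are allowed. Our dynamic program follows the container method of [2], which was extended to CMSO₂ in [9]. Even-hole-free graphs exclude a planar induced minor, but that alone is not enough: Bonnet and Chang [11] showed that Feedback Vertex Set can be NP-complete in such a class.

## 2 Technical Overview

Fix an integer $k\ge 0$ and a CMSO₂ sentence $\varphi$. A set $F\subseteq V(G)$ is *feasible* if $G[F]$ has treewidth at most $k$ and satisfies $\varphi$. Our main result is the following.

**Theorem 2.1.** *For all $k$ and $\varphi$ there is an algorithm with the following specifications:*

- **Input:** *An even-hole-free graph $G$ with integer vertex weights.*
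- **Output:** *A feasible set of maximum weight, or a report that there is no feasible set.*
- **Running time:** *$O(|G|^c)$ arithmetic operations, where $c$ depends only on $k$.*

Taking $k=1$ and $\varphi$ trivial solves Weighted Feedback Vertex Set. Other choices give a heaviest induced path, a heaviest induced matching and a longest hole. The exponent comes from Ramsey's theorem and is very large. Most of the work goes into the cleaning list.

**Theorem 2.2.** *For each $k$ there is a constant $c$ and an algorithm with the following specifications:*

- **Input:** *An even-hole-free graph $G$.*
- **Output:** *A list $\mathcal X$ of subsets of $V(G)$ with this property. Whenever $G[F]$ has treewidth at most $k$, there is a tree decomposition of $G$ in which every bag is contained in some $X\in\mathcal X$ with $|X\cap F|\le c$.*
- **Running time:** *$O(|G|^c)$.*

The proof has four steps.

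- We define $O(|G|^2)$ sets called *threads*. A separator with no large asteroidal set is covered by a bounded number of cliques and threads (Section 4).
- A large asteroidal set in a minimal separator forces a clique cutset on one side of the separator (Section 5).
- Using these cutsets, we replace a separator that has few vertices of $F$ by one that is covered by few cliques and threads, each with few vertices of $F$ (Section 6).
- We assemble these separators into a tree decomposition (Section 7).

Section 8 then derives Theorem 2.1.

## 3 Forbidden configurations and covering lemmas

**Lemma 3.1.** *Let $G$ be even-hole-free.*

(a) *The common neighbors of two nonadjacent vertices form a clique.*

(b) *If $x,y$ are nonadjacent, there are no three pairwise anticomplete connected subsets of $G\setminus\{x,y\}$ that each contain a neighbor of $x$ and a neighbor of $y$.*

(c) *There are no three disjoint paths $R_1,R_2,R_3$, at most one of length zero, where $R_i$ has ends $a_i,b_i$ and the edges between the paths are exactly those of the triangles $a_1a_2a_3$ and $b_1b_2b_3$.*

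(d) *Let $H$ be a hole and $Y$ a connected set disjoint from $H$. Suppose every vertex of $Y$ has either no neighbor in $H$, or exactly two, which are adjacent. Then all vertices of $Y$ with neighbors in $H$ have the same two neighbors there.*

*Proof.* Part (a) holds because there is no hole of length four. In (b) we would get three $xy$-paths, any two of which form a hole, and two of them have the same parity. In (c) the three induced cycles $R_i\cup R_j$ have even total length, so one is even. If (d) fails, take a shortest path in $Y$ between two vertices with different neighbor pairs. Together with $H$ it contradicts (c). ∎

We use two structural theorems. The first is a consequence of the star cutset theorem for proper wheels [4, 12]; see also [3].

**Theorem 3.2.** *Let $H$ be a hole in an even-hole-free graph $G$, and let $z$ have three pairwise nonadjacent neighbors in $H$. Then distinct components of $H\setminus N(z)$ lie in distinct components of $G\setminus N[z]$.*

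**Theorem 3.3** ([5]). *There is a constant $d$ with the following property. For every even-hole-free graph $G$ and every $W\subseteq V(G)$, there is a set $Y$ of at most $d$ vertices such that each component of $G\setminus N[Y]$ contains at most $|W|/2$ vertices of $W$.*

We also use Wagon's bound [22]: in a graph with no hole of length four, a set $X$ with $\alpha(X)\le m$ is a union of $\binom{m+1}{2}$ cliques. The next proof uses the duality method of Alon and Kleitman [15].

**Lemma 3.4.** *For each $m$ there is a constant $c$ with the following property. Let $H_1,H_2$ have no hole of length four, and let $\mathcal R\subseteq V(H_1)\times V(H_2)$. Suppose that among any $m$ members of $\mathcal R$, some two are equal or adjacent in one of the coordinates. Then there are sets $X_i\subseteq V(H_i)$ with $\alpha(X_i)\le c$ such that every $(v_1,v_2)\in\mathcal R$ has $v_1\in X_1$ or $v_2\in X_2$.*

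*Proof.* Gyárfás, Hubenko and Solymosi [16] proved that an $n$-vertex graph with no hole of length four and at least $\delta n^2$ edges has a clique of size $\Omega(\delta^2n)$. Substituting cliques for vertices creates no hole of length four, so we get a weighted version. Namely, there is $\varepsilon=\varepsilon(m)>0$ such that if two independent samples from a distribution on $V(H_i)$ are equal or adjacent with probability at least $1/m^2$, then some clique has probability at least $\varepsilon$.

Take any distribution on $\mathcal R$. Drawing $m$ independent samples shows that one of its two marginals satisfies this hypothesis. By the minimax theorem, there is therefore a random clique $K$ in the disjoint union of $H_1$ and $H_2$ such that each member of $\mathcal R$ has a coordinate in $K$ with probability at least $\varepsilon$.

Let $X_i$ consist of the vertices of $H_i$ that lie in $K$ with probability at least $\varepsilon/2$. Every member of $\mathcal R$ has a coordinate in $X_1\cup X_2$. Nonadjacent vertices are never both in $K$, so $\alpha(X_i)\le 2/\varepsilon$. ∎

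## 4 Pockets and threads

From here through Theorem 7.2, **$G$ is even-hole-free and has no clique cutset.**

A *pocket* of a vertex $u$ is a component of $G\setminus N[u]$. For distinct nonadjacent $x,y$, the *thread* $I(x,y)$ is the set of vertices $u$ such that $x$ and $y$ lie in different pockets of $u$.

A stable set $W$ is *asteroidal* if, for each $u\in W$, the set $W\setminus\{u\}$ lies within one pocket of $u$. Let $\mu(X)$ be the largest size of an asteroidal subset of $X$. Then $\mu$ is monotone and subadditive.

**Lemma 4.1.** *If $S$ is a minimal separator, then $G\setminus S$ has exactly two components. Moreover, $I(x,y)\subseteq S$ for all nonadjacent $x,y\in S$.*

*Proof.* The neighborhood of a third component would contain two nonadjacent vertices, contrary to Lemma 3.1(b). A vertex $u\notin S$ is anticomplete to one of the two components, and that component contains the interior of an $xy$-path. So $u\notin I(x,y)$. ∎

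We call the two components the *sides* of $S$.

**Lemma 4.2.** *Let $u,v$ be nonadjacent. Every pocket $O$ of $u$ that does not contain $v$ lies in the pocket of $v$ that contains $u$.*

*Proof.* The set $O$ is anticomplete to $v$. Since $N(O)\subseteq N(u)$ is not a clique, Lemma 3.1(a) gives $y\in N(O)$ nonadjacent to $v$. Then $O\cup\{y,u\}$ is connected and avoids $N[v]$. ∎

An *orientation* consists of a set $U\subseteq V(G)$ and a pocket $P(u)$ for each $u\in U$, such that any two of these pockets intersect. For $u,x\in U$, write $u\succ x$ if $x\notin N[u]\cup P(u)$. Let $G^*$ be obtained from $G[U]$ by adding the edge $ux$ whenever $u\succ x$, and write $N^*$ for neighborhoods in $G^*$.

The orientation *towards* a vertex $r$ has $U=V(G)\setminus N[r]$ and $r\in P(u)$ for all $u\in U$. In it, $u\succ x$ if and only if $u\in I(x,r)$.

**Lemma 4.3.** *For every orientation the following hold.*

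(a) *The relation $\succ$ is a strict partial order.*

(b) *If $u\succ x$, then $N^*[x]\subseteq N^*[u]$.*

(c) *$G^*$ is even-hole-free.*

(d) *Every stable set of $G^*$ is asteroidal in $G$. Every asteroidal subset of $U$ becomes stable in $G^*$ after at most one vertex is deleted.*

*Proof.* Let $u\succ x$. By Lemma 4.2, $P(u)$ lies in the pocket of $x$ that contains $u$. This pocket meets $P(x)$, so
$$P(u)\cup\{u\}\subseteq P(x).$$
In particular $x\not\succ u$. If $x\succ y$, then $y$ is anticomplete to $P(x)$, and so $u\succ y$. This proves (a).

For (b), let $y\ne u$ be a neighbor of $x$ in $G^*$. If $y\notin P(u)$, then $y\in N^*[u]$. If $y\in P(u)$, then $y\in P(x)$, which leaves only $y\succ x$. By Lemma 4.2, the pocket of $u$ containing $x$ lies in the pocket of $y$ containing $u$. The latter pocket is therefore not $P(y)$, so $y\succ u$.

By (b), no added edge lies in a hole of $G^*$. So every hole of $G^*$ is a hole of $G$, which proves (c).

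The first statement of (d) is immediate. If $W$ is asteroidal and $u\succ x$ with $u,x\in W$, then $u$ is above every other member of $W$. By (a) there is at most one such $u$. ∎

**Lemma 4.4.** *Every thread $I$ has $\mu(I)\le2$. If $\mu(X)\le m$, then $X$ is covered by $1+4\binom{m+1}2$ sets, each a clique or a thread $I(x,y)$ with $x,y\in X$.*

*Proof.* In the orientation towards $y$, the thread $I(x,y)$ is a clique of $G^*$ by Lemma 4.3(b). Now Lemma 4.3(d) gives the first statement.

For the second, we may assume that $X$ contains nonadjacent vertices $r,r'$. Their common neighbors form a clique. By symmetry it suffices to cover $X_r=X\setminus N[r]$ with $2\binom{m+1}2$ sets.

Orient towards $r$, and let $M$ be the set of minimal elements of $X_r$. Stable subsets of $M$ are asteroidal, so $M$ is a union of $\binom{m+1}2$ cliques. Every other vertex of $X_r$ is above a vertex of $M$. For one of these cliques $K$, let $U_K$ be the set of vertices of $X_r$ that are above some vertex of $K$. Each $u\in U_K$ is above every vertex of the nonempty set $K\setminus N(u)$.

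These sets are nested. Otherwise there are $u,u'\in U_K$ and $x,x'\in K$ such that $ux'$ and $u'x$ are edges, while $ux$ and $u'x'$ are not. Then $u,u'$ are nonadjacent, as there is no hole of length four. So $u'$ lies in the pocket of $u$ containing $x$, which gives $u\succ u'$. Symmetrically $u'\succ u$, a contradiction.

Hence, if $U_K$ is nonempty, some $x\in K$ is below all of it, and $U_K\subseteq I(x,r)$. ∎

## 5 Tripods and forks

Fix a minimal separator $S$ with sides $A$ and $B$. The following definitions refer to $B$, and apply to $A$ in the same way.

A *leg* is a path with one end, its *toe*, in $S$, and all other vertices in $B$. Its other end is its *tip*. A leg may have length zero. A *link* is a path with nonadjacent ends in $S$ and interior in $B$. Every link can be completed to a hole through $A$. Lemma 3.1(b), with $A$ as the third set, gives:

> (∗) If $x,y\in S$ are nonadjacent, any two connected subsets of $B$ that each contain neighbors of both $x$ and $y$ touch.

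A leg *lands* on a link if it is disjoint from the link and its tip is its only vertex with a neighbor in the link. Let $x,y,z\in S$ be pairwise nonadjacent.

- A *tripod* for $x,y,z$ consists of three disjoint legs with these toes, whose tips are pairwise adjacent, with no other edges between the legs.
- A *fork* for $x,y,z$ consists of a link $Q$ between two of them and a leg from the third that lands on $Q$. We require that the tip has two nonadjacent neighbors in $Q$, or has a unique neighbor in $Q$, which lies in $Q^*$.

**Lemma 5.1.** *Let $\{x,y,z\}\subseteq S$ be asteroidal. Then one side of $S$ has a tripod for it and no fork, and the other has a fork and no tripod.*

*Proof.* **(1)** *Each side has a tripod or a fork.*

It suffices to find a leg that lands on a link and whose tip has a neighbor in the interior of that link. Let $\Gamma\subseteq B$ be a minimal connected set containing neighbors of $x$, $y$ and $z$. If $\Gamma$ is the interior of a link between two of them, the third is such a leg.

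Otherwise take a link $Q$ between $x,y$ with $Q^*\subseteq\Gamma$. Take a shortest leg $L\subseteq\Gamma\cup\{z\}$ with toe $z$ whose tip $u$ has a neighbor in $Q^*$. By minimality $\Gamma=Q^*\cup(L\setminus z)$.

Suppose $L$ does not land on $Q$, say because $x$ has a neighbor in $L\setminus u$. By minimality, $y$ has no neighbor in $L$. Also by minimality, the only neighbor of $u$ in $Q^*$ is the neighbor of $x$ on $Q$. But then $\Gamma$ is the interior of a link between $z$ and $y$, a contradiction. This proves (1).

Tripods on both sides contradict Lemma 3.1(c). So it remains to prove:

**(2)** *The two sides do not both have forks.*

A fork takes one of two forms. Either it includes an induced subdivision of $K_{1,3}$ with leaves $x,y,z$, or one of the three toes has two nonadjacent neighbors in a link between the other two. If both sides have the first form, the two centers contradict Lemma 3.1(b). So we may assume that $z$ has two nonadjacent neighbors in an $xy$-link in $B$.

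If $z$ has a neighbor in some $xy$-link in $A$, then Theorem 3.2 gives $z\in I(x,y)$, which is impossible. Two cases remain.

- The fork in $A$ has the first form, with center nonadjacent to $z$. Then $z$ and this center contradict Lemma 3.1(b).
- Up to symmetry, $x$ has two nonadjacent neighbors in a $yz$-link in $A$. Then there are three $xz$-paths with pairwise anticomplete interiors: one in $A$, one in $B$, and one that runs through $A$ to $y$ and then through $B$. This again contradicts Lemma 3.1(b).

This proves (2). ∎

A set $Z\subseteq S$ is *forkless in $B$* if it is stable and no three of its vertices have a fork in $B$. For legs and links whose toes and ends are distinct vertices of a forkless set, two facts follow from the definition.

> (F1) If a leg lands on a link, the neighbors of its tip in the link are either two adjacent vertices or a single end.
>
> (F2) For $v\in B$, at most two of any family of pairwise anticomplete legs meet $N[v]$.

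### 5.1 Splitting two toes

Let $x_1,x_2\in S$ be nonadjacent, and let $t$ be anticomplete to both. We say $t$ *splits* $x_1,x_2$ if every link between them avoids $t$ and contains exactly two neighbors of $t$, which are adjacent.

Consider a tripod $P_1,P_2,P_3$ with toes $x_i$ and tips $t_i$. For $\{i,j\}=\{1,2\}$, we say $x_i$ *strays* if some leg with toe $x_i$ lands on $P_j\cup P_3$, and the neighbors of its tip there are two adjacent vertices other than the pair $t_j,t_3$.

**Lemma 5.2.** *Suppose $\{x_1,x_2,x_3\}$ is forkless, $P_1$ and $P_2$ have positive length, and neither $x_1$ nor $x_2$ strays. Then $t_3$ splits $x_1,x_2$.*

*Proof.* Let $Q$ be a link between $x_1$ and $x_2$. For $\{i,j\}=\{1,2\}$, let $L_i$ be the shortest subpath of $Q$ starting at $x_i$ whose last vertex $u_i$ has a neighbor in $P_j\cup P_3$. Then $L_i$ lands on $P_j\cup P_3$. The set $N_i$ of neighbors of $u_i$ there is $\{t_j,t_3\}$, $\{x_j\}$ or $\{x_3\}$.

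Suppose $N_1=\{x_2\}$. Then $Q^*$ is anticomplete to $(P_2\cup P_3)\setminus x_2$, which forces $N_2=\{x_1\}$. So $Q^*$ is anticomplete to $(P_1\cup P_2)^*$, contrary to (∗). Thus $N_1\ne\{x_2\}$, and similarly $N_2\neq\{x_1\}$.

If $t_3=x_3$, then $x_3$ has a neighbor in $Q^*$, and (F1) finishes the proof. So assume $t_3\ne x_3$.

**(1)** *$N_1\ne\{x_3\}$ and $N_2\ne\{x_3\}$.*

Suppose $N_1=\{x_3\}$. By (F1), the neighbors of $x_3$ in $Q$ are $u_1$ and the next vertex $v$. Let $Q'$ be the link $L_1\cup\{x_3\}$, and complete it to a hole $H$ through $A$. In $Y_1=Q^*\setminus L_1$, only $v$ has neighbors in $H$, namely $u_1$ and $x_3$.

The set $L_1\setminus x_1$ is anticomplete to $P_2$ and to $P_3\setminus x_3$. By (∗) applied to $x_1,x_3$, it touches $P_1\setminus x_1$. Follow $P_2\cup P_1$ from $x_2$ to the first vertex $u$ with a neighbor in $L_1\setminus x_1$. This gives a leg $M$ that contains $t_1$ and lands on $Q'$. By (F1), $u$ has exactly two neighbors in $H$, and they are adjacent. Neither is $x_3$. Put $Y_2=M\setminus x_2$.

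We claim that $Y_1\cup Y_2$ is connected. Note that $u_2\in Y_1$. If $N_2=\{t_1,t_3\}$, then $u_2$ is adjacent to $t_1\in Y_2$. If $N_2=\{x_3\}$, then $u_2=v$, so $Y_1$ is anticomplete to $P_3\setminus x_3$. Then (∗) applied to $x_2,x_3$ shows that $Y_1$ touches $P_2\setminus x_2\subseteq Y_2$.

Now $u$ and $v$ contradict Lemma 3.1(d). By symmetry, this proves (1).

So $u_1$ is the first and $u_2$ the last vertex of $Q$ with a neighbor in $P_3$, and for both that neighbor is $t_3$ alone. If $u_1=u_2$, then $Q$ and $P_3$ form a fork. If $u_1,u_2$ are distinct and nonadjacent, then the link $L_1\cup\{t_3\}\cup L_2$ and the leg $P_3\setminus t_3$ form a fork. Hence $u_1,u_2$ are adjacent, as required. ∎

Given $t$, we say a toe $x$ *reaches* a vertex $v$ if $v$ is the tip of a leg with toe $x$ that avoids $t$ and in which $v$ is the only neighbor of $t$.

**Lemma 5.3.** *Suppose $t$ splits $x_1,x_2$. Then no vertex is reached by both $x_1$ and $x_2$. Moreover, there is a clique $K\subseteq B\cap N(t)$ that meets every link between $x_1$ and $x_2$, such that each vertex of $K$ is reached by one of them.*

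*Proof.* Let $T_i$ be the set of vertices reached by $x_i$. Let $A_i$ be the union of the corresponding legs with their tips removed. Then $A_i$ is connected, contains $x_i$, and is anticomplete to $t$.

The set $A_1$ is anticomplete to $A_2\cup T_2$, since otherwise some link between $x_1,x_2$ would contain at most one neighbor of $t$. Likewise $A_2$ is anticomplete to $A_1\cup T_1$. In particular $T_1\cap T_2=\emptyset$. Every link between $x_1,x_2$ contains an edge between $T_1$ and $T_2$.

These edges form a half-graph, meaning that the sets $N(v)\cap T_2$ for $v\in T_1$ are nested. Otherwise there are $v,v'\in T_1$ and $w,w'\in T_2$ such that $vw,v'w'$ are edges and $vw',v'w$ are not. Take a $vv'$-path with interior in $A_1$ and a $ww'$-path with interior in $A_2$. Each forms an induced cycle with $t$, so each has odd length. Together they form an even hole, a contradiction.

Order $T_1$ as $v_1,\dots,v_n$ with decreasing neighborhoods in $T_2$. Choose $i$ maximal such that $\{v_1,\dots,v_i\}$ is a clique. If $i=n$, take $K=T_1$. Otherwise take
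$$K=\{v_1,\dots,v_i\}\cup\big(N(v_{i+1})\cap T_2\big).$$
The second set is complete to $v_1,\dots,v_{i+1}$, two of which are nonadjacent. So $K$ is a clique by Lemma 3.1(a). It meets every edge between $T_1$ and $T_2$. ∎

### 5.2 Remote vertices and combs

Fix $b\in B$. A vertex $v\in B$ is *remote* if some clique separates $v$ from $b$ in $G[B]$. Otherwise $v$ is *near*. Thus $b$ and its neighbors in $B$ are near.

**Lemma 5.4.** *If $O$ is a component of the set of remote vertices, then $N(O)\cap B$ is a clique. The set of near vertices is connected.*

*Proof.* We work in $G[B]$. A vertex is remote exactly when it lies in a connected set $Y$ such that $N(Y)$ is a clique and $b\notin N[Y]$. Let $Y$ be a maximal such set.

Suppose some $v\in N(Y)$ lies in another such set $Y'$. Since $N(Y)$ is a clique containing $v$, we have $N(Y)\subseteq N[Y']$. So $N(Y\cup Y')\subseteq N(Y')$, contrary to maximality. Hence the maximal sets $Y$ are the components of the set of remote vertices.

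It follows that a path between two near vertices contains no remote vertex, which gives the second statement. ∎

A *comb* consists of legs $P_i$ for $i\in\{0\}\cup I\cup J$, where $|I|=|J|=5$. Their toes $x_i$ are distinct and form a forkless set, and their tips are $t_i$. We require that:

- $P_i$ has positive length for each $i\neq0$;
- $P_i,P_j,P_0$ is a tripod for all $i\in I$ and $j\in J$;
- the sets $\bigcup_{i\in I}(P_i\setminus x_i)$ and $\bigcup_{j\in J}(P_j\setminus x_j)$ are both connected;
- with respect to $t_0$, either all or none of the toes $x_i$ with $i\neq0$ reach $b$.

**Lemma 5.5.** *In every comb there is $i\ne0$ such that every leg with toe $x_i$ and a near tip contains a neighbor of $t_0$.*

*Proof.* **(1)** *For each $j\in J$, there are at most two $i\in I$ such that $x_i$ strays in the tripod $P_i,P_j,P_0$.*

Let $Q=P_j\cup P_0$ and $\Gamma=\bigcup_{i\in I}(P_i\setminus x_i)$. If $x_i$ strays, let $F_i$ be a leg showing this, and let $e_i$ be the edge of $Q$ on which it lands. Lemma 3.1(d), applied to a hole completing $Q$, shows that $F_i\setminus x_i$ is anticomplete to $\Gamma$.

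If three toes stray, then two such edges $e_i,e_{i'}$ lie in the same leg $P\in\{P_j,P_0\}$. The set $P^*$ is anticomplete to $\Gamma$. Suppose that $e_i\ne e_{i'}$, or that $F_i$ touches $F_{i'}$. Then $(F_i\setminus x_i)\cup(F_{i'}\setminus x_{i'})\cup P^*$ includes a connected set containing neighbors of both $x_i$ and $x_{i'}$. This set and $\Gamma$ contradict (∗).

So $e_i=e_{i'}$, and $F_i$ is anticomplete to $F_{i'}$. Let $h$ be the end of $e_i$ closer to the tip of $P$. Then $F_i\cup\{h\}\cup F_{i'}$ is a link. The component of $Q\setminus h$ that does not contain the toe of $P$ lands on this link at $h$ alone. This is a fork, a contradiction, which proves (1).

The same holds with $I$ and $J$ exchanged. As $25>10+10$, there is a pair $i\in I$, $j\in J$ in whose tripod neither $x_i$ nor $x_j$ strays. By Lemma 5.2, $t_0$ splits $x_i,x_j$. Let $K$ be the clique from Lemma 5.3. The two toes do not both reach $b$, so neither does, and $b\notin K$.

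Suppose both toes have legs with near tips and with no neighbor of $t_0$. These legs avoid $K$, and their tips lie in the component of $B\setminus K$ containing $b$. So some link between $x_i,x_j$ avoids $K$, a contradiction. ∎

A *head* is a leg of positive length whose tip is near and whose interior vertices are all remote. We can now prove the main result of this section.

**Theorem 5.6.** *There is an absolute constant $n_0$ with the following property. Let $Z\subseteq S$ be forkless in $B$. For each $x\in Z$, let $L_x$ be a head with toe $x$ and tip $q_x$. If the tips are distinct and pairwise nonadjacent, then $|Z|<n_0$.*

*Proof.* Suppose $Z$ is large. By Lemma 5.4, the sets $L_x\setminus x$ are pairwise anticomplete, and there is a path $R_x$ of near vertices from $q_x$ to $b$.

Order $Z$. For each pair $x<y$, record four facts: whether $x$ has a neighbor in $L_y\setminus y$, whether $L_x$ touches $R_y$, and the same two with $x,y$ exchanged. By Ramsey's theorem we may assume that all pairs have the same record.

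No toe has a neighbor in another head. Otherwise some two toes would both have neighbors in two of the sets $L_y\setminus y$, contrary to (∗). So the heads are pairwise anticomplete.

**(1)** *No head $L_x$ touches a path $R_y$ with $y\neq x$.*

Otherwise one of these paths, $R$ say, is touched by at least 35 other heads. Shorten each of these heads so that it ends at its first vertex with a neighbor in $R$. By (F2), at least 33 of the resulting legs avoid $N[b]$; keep 33 of them. The *span* of a leg is the shortest subpath of $R$ containing all neighbors of its tip in $R$.

Let $r\in R$. By (F2), at most two tips are adjacent to $r$. At most one tip has neighbors in two components of $R\setminus r$. Indeed, two such tips would contradict Lemma 3.1(b), the third set consisting of $A$ and the rest of their legs. So every vertex of $R$ lies in at most three spans, and eleven legs have pairwise disjoint spans.

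Let $P_0$ be the middle one of these, with tip $t_0$. Index the five before it by $I$ and the five after it by $J$. The leg $P_0$ lands on the link formed by its two neighboring legs and the part of $R$ between their spans. By (F1), the span of $P_0$ is an edge $t^-t^+$, with $t^-$ first.

Extend each leg indexed by $I$ along $R$ to $t^-$, starting from the last neighbor of its tip. Extend those indexed by $J$ to $t^+$ in the same way. No toe reaches $b$, since $t_0\notin N[b]$. So these legs form a comb. For each $i\ne0$, the leg $P_i\setminus t_i$ has its tip in $R$ and contains no neighbor of $t_0$. This contradicts Lemma 5.5, and proves (1).

For $x\in Z$, let $M_x$ be a path from $x$ to $b$ in $L_x\cup R_x$. Let $U=\bigcup_{x\in Z} M_x$. By (1), each $x\in Z$ has exactly one neighbor in $U$, and $L_x$ is anticomplete to $M_y$ for all $y\ne x$.

**(2)** *$U$ has an induced subgraph that is the line graph of a tree $T$, with $Z$ as the set of edges at the leaves of $T$.*

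Start with a link in $U$ between two toes, and add the other toes one at a time. Let $\Gamma$ be the current line graph. Take a shortest leg in $U$ from a new toe whose tip $u$ has a neighbor in $\Gamma$. The tip is adjacent to no toe in $\Gamma$. So by (F1), on each link in $\Gamma$ it has either no neighbor or exactly two, which are adjacent.

Any two edges of a tree lie on a common path between leaves. It follows that the neighbors of $u$ in $\Gamma$ are exactly the edges of the tree at some vertex that is not a leaf. Adding the leg therefore attaches a new path to the tree at that vertex. This proves (2).

As $Z$ is large, $T$ has a path containing 15 vertices of degree at least three, or a vertex of degree at least 21. In each case we choose a leg $P_0$, and an index $y$ with $t_0\in M_y$. We then complete $P_0$ to a comb whose other toes differ from $y$.

In the first case, each of the 15 vertices gives a leg that joins the path there. These legs are pairwise anticomplete. By (F2), one of the three middle legs avoids $N[b]$; let it be $P_0$. Choose five legs on each side of $P_0$ with toes other than $y$. Extend them along the path to the vertex of $T$ where $P_0$ joins it.

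In the second case, there are 21 legs whose tips form a clique, with no other edges between them. Let $P_0$ be one of them. At least 19 others have toes different from $y$. Among these there are ten whose toes all reach $b$, or ten whose toes all fail to. Divide them between $I$ and $J$.

In both cases we have a comb. For each $i\ne0$, the head $L_{x_i}$ is anticomplete to $M_y$, and hence to $t_0$. This contradicts Lemma 5.5. ∎

## 6 Separating two vertices

Different asteroidal sets in one separator may be forkless on different sides. We first move the separator so that only one side matters.

**Lemma 6.1.** *There is an absolute constant $m$ with the following property. Let $S$ be a minimal separator with sides $A,B$, and let $b\in B$. Then there is a minimal separator $S'$ with sides $A'\supseteq A$ and $B'\ni b$ such that:*

(a) *$\alpha(I(x,y)\setminus S)\le m$ for all nonadjacent $x,y\in S'$;*

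(b) *no asteroidal subset of $S'$ of size $m$ is forkless in $B'$.*

*Proof.* As $G$ has no hole of length four, two stable sets of size $p$ have only $O(p^{3/2})$ pairs of equal or adjacent vertices between them. So we can fix $p$ with the following property, which a random choice verifies. From any $n_0$ stable sets of size $p$, one can choose distinct, pairwise nonadjacent representatives.

For $s\in S$, let $\pi(s)$ be the set of tips of heads with toe $s$. Call $s$ *narrow* if it is nonadjacent to $b$ and $\alpha(\pi(s))<p$. Otherwise call it *wide*. Let $S^*$ consist of the wide vertices together with the sets $\pi(s)$ for narrow $s$. Then $b\notin S^*$.

Every path from $S$ to $b$ meets $S^*$: consider its last vertex in $S$ and the first near vertex after that. So the component $B'$ of $G\setminus S^*$ containing $b$ lies in $B$. For the same reason, if $L$ is a head with a narrow toe and tip $q$, then $L\setminus q$ is anticomplete to $B'$.

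Put $S'=N(B')$. For $x\in S'\cap S$, let $s_x=x$ and $L_x=\{x\}$. For $x\in S'\setminus S$, choose a head $L_x$ with tip $x$ and a narrow toe $s_x$. Each vertex of $S'$ has a neighbor in the component $A'$ of $G\setminus S'$ that includes $A$. So $S'$ is a minimal separator with sides $A'$ and $B'$.

To prove (a), let $u\in I(x,y)\setminus S$. By Lemma 4.1, $u\in S'\setminus S$, so $u$ is near and anticomplete to $A$. Since $L_x\cup A\cup L_y$ is connected, $u$ has a neighbor in $L_x\setminus x$ or in $L_y\setminus y$. In the first case $s_x$ is narrow and $u\in\pi(s_x)$, and similarly in the second. Hence $\alpha(I(x,y)\setminus S)<2p$.

To prove (b), let $W\subseteq S'$ be asteroidal and forkless in $B'$. By Lemma 5.1, every triple in $W$ has a tripod in $B'$.

**(1)** *$|W\cap S|<n_0+2$.*

Tripods in $B'$ with toes in $S$ are tripods in $B$. So $W\cap S$ is forkless in $B$, by Lemma 5.1. Its members are wide, and by (F2) at most two are adjacent to $b$. If there were $n_0$ others, the choice of $p$ would give heads contradicting Theorem 5.6. This proves (1).

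**(2)** *$|W\setminus S|$ is bounded by an absolute constant.*

For $x\in W\setminus S$, fewer than $p$ members of $W$ lie in $\pi(s_x)$. So there is $W'\subseteq W\setminus S$ with $|W'|\ge|W\setminus S|/2p$ such that $y\notin\pi(s_x)$ for all distinct $x,y\in W'$. For such $x,y$, the heads $L_x,L_y$ are disjoint, and the only possible edge between them is $s_xs_y$.

No three of the toes $s_x$ are pairwise adjacent. Otherwise their heads, reversed, would form a tripod in $A'$ for a triple that also has one in $B'$. So if $W'$ is large, Ramsey's theorem gives a stable set $Z$ of $n_0$ of these toes.

The set $Z$ is asteroidal, because $s_z$ has no neighbor in the connected set $L_x\cup B'\cup L_y$. Adding the heads to a tripod in $B'$ gives a tripod in $B$. So $Z$ is forkless in $B$ by Lemma 5.1, contrary to Theorem 5.6. This proves (2), and hence (b). ∎

Now fix a set $F$ such that $G[F]$ has treewidth at most $k$. Constants may depend on $k$ from now on. Since $G[F]$ is $(k+1)$-colorable, every set $X$ has $|X\cap F|\le(k+1)\alpha(X)$.

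A *basic set* is a maximal clique or a thread. A set is *$c$-light* if it is contained in a union of at most $c$ basic sets, each with at most $c$ vertices in $F$. A $c$-light set $X$ has $\mu(X)\le2c$ and $|X\cap F|\le c^2$.

**Theorem 6.2.** *There is a constant $c_0$ such that any two nonadjacent vertices $a,b$ are separated by a $c_0$-light minimal separator.*

*Proof.* Suppose $G[F\cup\{a,b\}]$ has $2k+3$ internally disjoint $ab$-paths. Contracting their interiors gives a minor of $G[F]$, which is $(k+1)$-colorable. So three of the interiors are pairwise anticomplete, contrary to Lemma 3.1(b).

By Menger's theorem, at most $2k+2$ vertices therefore separate $a$ from $b$ in $G[F\cup\{a,b\}]$. Add to them all vertices outside $F\cup\{a,b\}$, and pass to a minimal separator $S$ between $a$ and $b$. Then $|S\cap F|\le 2k+2$.

Apply Lemma 6.1 to obtain $S'$, with $a\in A'$ and $b\in B'$. By Lemma 6.1(a), each thread $I(x,y)$ with $x,y\in S'$ contains boundedly many vertices of $F$. By Lemma 6.1(b), Lemma 5.1 and Ramsey's theorem, there is a constant $n_1$ such that:

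**(1)** *Every asteroidal subset of $S'$ of size $n_1$ includes a set of size $\max(n_0,3)$ that is forkless in $A'$.*

By (1) and (F2), $\mu(S'\cap N(a))<n_1$.

Define near vertices and heads in $A'$ with respect to $a$. Let $\mathcal R$ be the set of pairs $(s,q)$ such that $s\in S'\setminus N(a)$ and $q$ is the tip of a head with toe $s$. No such $q$ equals $a$. Let $G^*$ arise from the orientation towards $a$.

By Lemma 4.3(d), statement (1) and Theorem 5.6, the set $\mathcal R\subseteq V(G^*)\times V(G)$ satisfies the hypothesis of Lemma 3.4 for $n_1$. So there are sets $X\subseteq S'$ and $Y\subseteq A'\setminus\{a\}$ such that every $(s,q)\in\mathcal R$ has $s\in X$ or $q\in Y$. Here $\alpha(Y)$ is bounded, and by Lemma 4.3(d) so is $\mu(X)$.

Consider a path from $a$ to $b$, and let $s$ be its first vertex in $S'$. Either $s\in N(a)$, or the path includes a head with toe $s$. So
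$$(S'\cap N(a))\cup X\cup Y$$
separates $a$ from $b$. This set is $c_0$-light for a constant $c_0$, by Lemma 4.4 and Wagon's bound. Any minimal separator between $a$ and $b$ inside it is as required. ∎

## 7 Cleaning a tree decomposition

**Lemma 7.1.** *There is a constant $c_1$ such that for every $S\subseteq V(G)$ there are $c_1$-light sets $X_1,X_2$ with the following properties:*

(a) *$\mu(S\cap B)\le\mu(S)/2+c_1$ for every component $B$ of $G\setminus X_1$;*

(b) *$|S\cap F\cap B|\le|S\cap F|/2$ for every component $B$ of $G\setminus X_2$.*

*Proof.* For (a), let $W$ be a largest asteroidal subset of $S$. For (b), let $W=S\cap F$. Call a set *big* if it contains more than half of $W$.

Suppose first that some $c_0$-light minimal separator $X$ has no big side. Then $X$ satisfies (b). For (a), let its sides be $A,B$, and let $W'\subseteq S\cap B$ be asteroidal. Orient towards a vertex of $A$. By Lemma 4.3(d), after deleting at most one vertex from $W'$, each remaining $u$ has all the others in its pocket that includes $A$. Treat $W\cap A$ in the same way, orienting towards a vertex of $B$. The union of the two remaining sets is asteroidal. Since $|W\cap A|\ge|W|/2-2c_0$, we get $|W'|\le|W|/2+2c_0+2$.

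So assume that every $c_0$-light minimal separator has a big side. Let $U$ be the set of vertices that lie in the non-big side of some such separator. By Theorem 6.2, $K=V(G)\setminus U$ is a clique. Each $u\in U$ has a big pocket $P(u)$, and these pockets form an orientation.

By Lemma 4.3(c) and Theorem 3.3, there is $Y\subseteq U$ with $|Y|\le d$ such that no component of $G^*\setminus N^*[Y]$ is big. By Lemma 4.3(b), we may take each $y\in Y$ maximal under $\succ$. For each $y\in Y$, choose a $c_0$-light minimal separator $X_y$ with sides $A_y,B_y$, where $y\in A_y$ and $B_y$ is big.

**(1)** *No edge of $G^*$ joins $A_y$ to $B_y$.*

If $u\in A_y\cap U$, then $B_y\subseteq P(u)$, so $u$ is above no vertex of $B_y$. If $u\in B_y\cap U$ is above a vertex of $A_y$, then $u\succ y$, because $A_y$ lies in a single pocket of $u$. This contradicts the maximality of $y$, and proves (1).

Put $X=K\cup\bigcup_{y\in Y}X_y$. This set is $c$-light for a constant $c$. Each component $B$ of $G\setminus X$ lies in a component $B^*$ of $G^*\setminus X$. By (1), either $B^*\subseteq A_y$ for some $y$, or $B^*$ avoids $N^*[Y]$. In both cases $B^*$ is not big. This gives (b).

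For (a), let $W'\subseteq S\cap B$ be asteroidal, and put $W''=W\setminus(X\cup B^*)$. Then $|W''|\ge|W|/2-\mu(X)$. Delete at most one vertex from each of $W'$ and $W''$, as in Lemma 4.3(d). The union of what remains is stable in $G^*$, and hence asteroidal. So $|W'|\le|W|/2+\mu(X)+2$. ∎

The next proof follows the recursive construction of Robertson and Seymour [19].

**Theorem 7.2.** *There is a constant $c_2$ such that $G$ has a tree decomposition whose bags are all $c_2$-light.*

*Proof.* Let $C$ be a sufficiently large constant. A *block* is a side of a minimal separator $S$ with $\mu(S)\le C$ and $|S\cap F|\le C$. By Lemmas 4.1 and 4.4, such an $S$ is $c$-light for a constant $c$ depending on $C$. We prove the following by induction on $|D|$.

**(1)** *For every block $D$, the graph $G[N[D]]$ has a tree decomposition with $c_2$-light bags, one of which includes $N(D)$.*

Let $S=N(D)$, and let $A$ be the other side of $S$. As $S$ is not a clique, it contains nonadjacent vertices $s,s'$. Let $X_0$ be a $c_0$-light set separating them. Take $X_1,X_2$ from Lemma 7.1, and put $X=X_0\cup X_1\cup X_2$.

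Let $E$ be a component of $D\setminus X$. For $i=1,2$, the set $N(E)\setminus X$ lies in $S$ and in a single component of $G\setminus X_i$. So $\mu(N(E))$ and $|N(E)\cap F|$ are both at most $C/2$ plus a constant independent of $C$. We may therefore assume that both are at most $C$.

Let $A_E$ be the component of $G\setminus N[E]$ that includes $A$. Then $N(A_E)\subseteq N(E)$ is a minimal separator. Its other side $\widehat E$ is a block with $E\subseteq\widehat E\subseteq D$. One of $s,s'$ has no neighbor in $E$, and so lies in $A_E$. This vertex has a neighbor in $D$, so $\widehat E\ne D$.

Let $E,E'$ be distinct components of $D\setminus X$. Then $E'$ lies in $\widehat E$ or in $A_E$.

- If $E'\subseteq\widehat E$, then $A_E\subseteq A_{E'}$, and so $\widehat{E'}\subseteq\widehat E$.
- If $E'\subseteq A_E$ and $E\subseteq A_{E'}$, then $\widehat E$ is anticomplete to $E'$ and meets $A_{E'}$. So $\widehat E\subseteq A_{E'}$, and $\widehat E$ is anticomplete to $\widehat{E'}$.

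Thus the maximal sets $\widehat E$ are pairwise anticomplete, and they cover $D\setminus X$. Let $\beta$ be what remains of $N[D]$ after they are deleted. Then $S\subseteq\beta\subseteq S\cup X$, so $\beta$ is $c_2$-light for a suitable constant $c_2$. Also $\beta$ includes $N(\widehat E)$ for each maximal $\widehat E$. Attaching the decompositions given by induction to the bag $\beta$ proves (1).

If $G$ is complete, one bag suffices. Otherwise Theorem 6.2 gives a minimal separator whose sides are both blocks, and we join their decompositions. ∎

**Proof of Theorem 2.2.** Let $G$ be any even-hole-free graph. By Tarjan's algorithm [21], we find a tree decomposition with at most $|G|$ bags, in which each bag induces a graph with no clique cutset and adjacent bags meet in a clique.

Each of these induced subgraphs has $O(|G|^2)$ threads and $O(|G|^2)$ maximal cliques [14], and we can list them in polynomial time. For each subgraph, output all unions of at most $c_2$ of its basic sets.

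Given $F$, apply Theorem 7.2 to each subgraph. In any tree decomposition, every clique lies in a bag, so the resulting decompositions can be joined into one of $G$. Each of its bags lies in a listed set with at most $c_2^2$ vertices of $F$. ∎

## 8 The Algorithm

We need the standard finiteness property of CMSO₂; see [10, 13]. It applies because having treewidth at most $k$ is itself definable.

**Theorem 8.1.** *Fix $k,\varphi,t$. Let $P,J\subseteq V(G)$ be disjoint, where $|P|\le t$ and $G[P\cup J]$ has treewidth at most $k$. One can compute in linear time a type $\tau_P(J)$, from a set of bounded size, with the following property. If $\tau_P(J)=\tau_P(J')$, and $M$ is disjoint from $P$ and anticomplete to $J\cup J'$, then $P\cup J\cup M$ is feasible if and only if $P\cup J'\cup M$ is.*

For induced forests, $\tau_P(J)$ is just the partition of $P$ given by the components of $G[P\cup J]$. We are ready to prove the main theorem, which we restate.

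**Theorem 2.1.** *For all $k$ and $\varphi$ there is an algorithm with the following specifications:*

- **Input:** *An even-hole-free graph $G$ with integer vertex weights.*
- **Output:** *A feasible set of maximum weight, or a report that there is no feasible set.*
- **Running time:** *$O(|G|^c)$ arithmetic operations, where $c$ depends only on $k$.*

*Proof.* Break ties lexicographically, as in [18]: replace the weight $w$ of the $i$th vertex by $2^{|G|+1}w+2^i$. Distinct sets now have distinct weights. Compute the list $\mathcal X$ of Theorem 2.2, and let $c'$ be the constant in that theorem. We use Theorem 8.1 with $t=2c'$.

To *reduce* a list of sets with respect to $P$, first discard every $J$ for which $G[P\cup J]$ has treewidth greater than $k$. Then keep only the heaviest set of each type.

A *state* is a triple $(X,P,D)$, where $X\in\mathcal X$, $P\subseteq X$, $|P|\le c'$, and $D$ is a component of $G\setminus X$. We also have the state $(\emptyset,\emptyset,V(G))$. Each state holds a list of subsets of $D$, initially empty.

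For $X'\in\mathcal X$ and $P'\subseteq X'$ with $|P'|\le c'$, we *update* $(X,P,D)$ by $(X',P')$ as follows.

- Let $D_1,\dots,D_m$ be the components of $G\setminus X'$ that meet $D$. Start with the working list $\{\emptyset\}$.
- For $i=1,\dots,m$, replace the working list by all sets $J\cup(J_i\cap D)$, where $J$ is in the working list and $J_i$ is in the list of $(X',P',D_i)$. Then reduce with respect to $P\cup(P'\cap D)$.
- Add $P'\cap D$ to each set in the working list. Merge the result into the list of $(X,P,D)$, and reduce with respect to $P$.

We perform $|G|+1$ rounds, each consisting of all possible updates. We then output the heaviest feasible set in the list of $(\emptyset,\emptyset,V(G))$, if there is one. All lists have bounded size, so the running time is as stated.

To prove correctness, suppose a feasible set exists, and let $F$ be the heaviest.

**(1)** *Let $P\subseteq F$ with $|P|\le t$. Let $E$ be disjoint from $P$, with $F\cap N(E)\subseteq P$. Then reducing a list of subsets of $E$ with respect to $P$ never discards $F\cap E$.*

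A heavier set of the same type could replace $F\cap E$ in $F$, by Theorem 8.1. This would give a heavier feasible set, which proves (1).

Call a state *correct* if $P=F\cap X$ and its list contains $F\cap D$. By (1), a correct state stays correct.

**(2)** *Let $P=F\cap X$ and $P'=F\cap X'$. If every state $(X',P',D_i)$ is correct, then updating $(X,P,D)$ by $(X',P')$ makes it correct.*

Put $E_i=D\cap(D_1\cup\dots\cup D_i)$. Then $N(E_i)\subseteq X\cup(X'\cap D)$. By (1) and induction, the working list contains $F\cap E_i$ after step $i$. So $F\cap D$ is merged into the list, and it survives the reduction. This proves (2).

Take the tree decomposition that Theorem 2.2 provides for $F$. We may assume it has at most $|G|$ nodes, and we root it. For a node $v$, let $\beta_v$ be its bag, and choose $X_v\in\mathcal X$ with $\beta_v\subseteq X_v$ and $|X_v\cap F|\le c'$. Let $V_v$ be the set of vertices outside $\beta_v$ that occur in bags below $v$.

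We claim that if $v$ has height $h$, then after $h$ rounds every state $(X_v,F\cap X_v,D)$ with $D\subseteq V_v$ is correct. For a leaf there is no such state. Otherwise $D$ is connected and avoids $\beta_v$, so $D\subseteq V_u\cup\beta_u$ for some child $u$ of $v$. Every component of $G\setminus X_u$ that meets $D$ lies in $V_u$. The claim now follows from (2) by induction.

Every component of $G\setminus X_v$ lies in $V_v$ when $v$ is the root. So one more application of (2) shows that the list of $(\emptyset,\emptyset,V(G))$ contains $F$. ∎

## References

[1] T. Abrishami, M. Chudnovsky, C. Dibek, S. Thomassé, N. Trotignon and K. Vušković. Graphs with polynomially many minimal separators. *J. Combin. Theory Ser. B* 152 (2022).

[2] T. Abrishami, M. Chudnovsky, M. Pilipczuk, P. Rzążewski and S. Thomassé. Induced subgraphs of bounded treewidth and the container method. *SODA* 2021.

[3] T. Abrishami, M. Chudnovsky and K. Vušković. Induced subgraphs and tree decompositions I. Even-hole-free graphs of bounded degree. arXiv:2009.01297.

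[4] L. Addario-Berry, M. Chudnovsky, F. Havet, B. Reed and P. Seymour. Bisimplicial vertices in even-hole-free graphs. *J. Combin. Theory Ser. B* 98 (2008).

[5] M. Chudnovsky, P. Gartland, S. Hajebi, D. Lokshtanov and S. Spirkl. Induced subgraphs and tree decompositions XV. Even-hole-free graphs with bounded clique number have logarithmic treewidth. arXiv:2402.14211.

[6] M. Chudnovsky, P. Gartland, S. Hajebi, D. Lokshtanov and S. Spirkl. Tree independence number IV. Even-hole-free graphs. *SODA* 2025; arXiv:2407.08927.

[7] M. Conforti, G. Cornuéjols, A. Kapoor and K. Vušković. Even-hole-free graphs, Parts I and II. *J. Graph Theory* 39 and 40 (2002).

[8] L. Cook. *On recognition algorithms and structure of graphs with restricted induced cycles.* PhD thesis, Princeton University; arXiv:2312.11876.

[9] M. Chudnovsky, R. McCarty, M. Pilipczuk, M. Pilipczuk and P. Rzążewski. Sparse induced subgraphs in $P_6$-free graphs. *SODA* 2024.

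[10] B. Courcelle and J. Engelfriet. *Graph Structure and Monadic Second-Order Logic.* Cambridge University Press, 2012.

[11] É. Bonnet and Y. Chang. Max Independent Set remains NP-hard when excluding a planar induced minor (and more). arXiv:2609.11285.

[12] M. V. G. da Silva and K. Vušković. Decomposition of even-hole-free graphs with star cutsets and 2-joins. *J. Combin. Theory Ser. B* 103 (2013).

[13] F. Fomin, I. Todinca and Y. Villanger. Large induced subgraphs via triangulations and CMSO. *SIAM J. Comput.* 44 (2015).

[14] M. Farber. On diameters and radii of bridged graphs. *Discrete Math.* 73 (1989).

[15] N. Alon and D. Kleitman. Piercing convex sets and the Hadwiger–Debrunner $(p,q)$-problem. *Adv. Math.* 96 (1992).

[16] A. Gyárfás, A. Hubenko and J. Solymosi. Large cliques in $C_4$-free graphs. *Combinatorica* 22 (2002).

[17] D. Lokshtanov, M. Pilipczuk and P. Rzążewski. Finding large sparse induced subgraphs in graphs of small (but not very small) tree-independence number. arXiv:2601.15861.

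[18] L. Cook and P. Seymour. Detecting a long even hole. *European J. Combin.* 104 (2022); arXiv:2009.05691.

[19] N. Robertson and P. Seymour. Graph minors XIII. The disjoint paths problem. *J. Combin. Theory Ser. B* 63 (1995).

[20] N. L. D. Sintiari and N. Trotignon. (Theta, triangle)-free and (even hole, $K_4$)-free graphs. Part 1: Layered wheels. *J. Graph Theory* 97 (2021).

[21] R. E. Tarjan. Decomposition by clique separators. *Discrete Math.* 55 (1985).

[22] S. Wagon. A bound on the chromatic number of graphs without certain induced subgraphs. *J. Combin. Theory Ser. B* 29 (1980).
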